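# Eight distinct phases of 3d interacting time-reversal-invariant insulators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that 3d lattice insulators with conserved charge and odd time reversal form at least eight distinct phases when arbitrary short-range interactions are allowed, as predicted by Wang, Potter and Senthil. Band theory accounts for two of them. None of the seven nontrivial phases has a symmetric invertible surface. The main step is two-dimensional. For every invertible state with conserved charge, we construct two square roots of the spin of the fermion-parity flux, one from the charge and one from modular conjugations. Their ratio is a microscopic version of the sign $(-1)^{(c-\sigma_H)/8}$.

## 1. Introduction

Time-reversal-invariant (TRI) band insulators in 3d carry the strong $\mathbb Z_2$ invariant of Fu, Kane and Mele [1]. It equals the parity of the winding number of the sewing matrix. This was proposed in [2], established in [3], and proved directly by Gawędzki [4] by means of the Wess-Zumino action. All such formulas presuppose independent electrons. For interacting electrons, Wang, Potter and Senthil [5] argued that $\mathbb Z_2$ is replaced by $\mathbb Z_2^3$, with two generators that have no band analogue. The same group follows from invertible field theory [6]. On the lattice, many-body indices are known in 2d [7, 8], but we know of no published proof that the eight 3d phases are distinct.

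We give such a proof. The hardest generator lies outside group cohomology [9, 10]. It is recognized by a domain wall with Hall conductance $\sigma_H=0$ and chiral central charge $c=8$. To exploit this, one needs $c$ modulo 16 for an arbitrary 2d invertible state, together with the spin-charge relation $c\equiv\sigma_H$ mod 8 of [5, 11]. We construct an invariant that plays the role of $e^{2\pi ic/16}$ and prove that relation for it.

The closest earlier work is Sopenko's. In [12] he defined the spins of parity fluxes and of twist defects, which conjecturally give $c$ modulo 24. In [13] he used canonical purification to fix the charge of a twist defect, for spin systems only. Our conical setting and the definition of our invariant adapt these ideas to fermions. The new 2d result is the identity that ties this invariant to the parity flux. We also borrow the domain-wall picture from [2], the flux statistics from [14], and the reduction to a mirror plane from [15].

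Sec. 2 states the result and reduces it to two propositions. Secs. 3 and 4 prepare the tools, and Sec. 5 constructs the 2d invariant. Secs. 6 and 7 prove the two propositions.

## 2. Statement of the main result

At each $x\in\mathbb Z^3$ we place a finite-dimensional Hilbert space with a charge $Q_x$ of integer spectrum and an antiunitary $T_x$ such that
$$[T_x,Q_x]=0,\qquad T_x^2=(-1)^{Q_x}.\tag{2.1}$$
The grading is $(-1)^{Q_x}$, and all tensor products are graded. The quasi-local algebra $\mathfrak A$ carries the automorphisms $r_t=\mathrm{Ad}\,e^{itQ}$, the parity $F=r_\pi$, and an antilinear $\tau$ with $\tau^2=F$ and $\tau r_t=r_{-t}\tau$.

For a state or representation $\lambda$ and an automorphism $\alpha$, put $\lambda^\tau=\overline{\lambda\circ\tau}$ and $\alpha^\tau=\tau^{-1}\alpha\tau$. Then $(\lambda\circ\alpha)^\tau=\lambda^\tau\circ\alpha^\tau$. A state $\varphi$ is *symmetric* if it is $r_t$-invariant and $\varphi^\tau=\varphi$. Product states, denoted $\Pi$, are assumed pure and $r_t$-invariant.

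A *locally generated automorphism* (LGA) is the time-one evolution generated by an even self-adjoint interaction $\Phi_t(X)$, piecewise continuous in $t$, with
$$\sup_{t,x}\sum_{X\ni x}\|\Phi_t(X)\|(1+\operatorname{diam}X)^m<\infty\quad\text{for all }m.\tag{2.2}$$
It is *charge-conserving* if each term is $r_t$-invariant, and *symmetric* if in addition $\tau\Phi_t(X)=-\Phi_t(X)$. We write $\alpha^\Lambda$ for the LGA generated by the terms inside $\Lambda$. We write $\alpha_+$ and $\alpha_-$ for the truncations to $x_3\ge0$ and $x_3<0$.

Two symmetric states are *equivalent* if a symmetric LGA relates them after stacking with symmetric product states and an on-site identification that respects $r_t$ and $\tau$. The spectral flow along a symmetric gapped path is such an LGA [16, 17]. An $r_t$-invariant pure state $\varphi$ is *invertible* if $\varphi\otimes\varphi'=\Pi\circ\alpha$ for some $\varphi'$ and some charge-conserving LGA $\alpha$.

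We now define three states.

**The band insulator $\psi$.** Let $P(k)$ be a smooth family of projectors on $\mathbb T^3$ with $\Theta P(k)\Theta^{-1}=P(-k)$, where $\Theta^2=-1$. The valence bundle has a global frame $e_i(k)$, with sewing matrix $w_{ij}(k)=\langle e_i(-k)|\Theta e_j(k)\rangle$. By [4, Sec. 5], the strong invariant satisfies
$$KM^s\equiv\nu(w)\ \mathrm{mod}\ 2,\qquad \nu(w)=\frac1{24\pi^2}\int_{\mathbb T^3}\mathrm{tr}(w^{-1}dw)^3.\tag{2.3}$$
We fix $P$ with $KM^s=1$ and let $\psi$ be its Fock state. After adding trivial bands, we may assume that a smooth path of projectors, not TRI, joins $P$ to a constant $\Theta$-invariant projector $P_0$.

**The state $\psi_3$.** This is the same Fock state for fermions of charge 3.

**The paramagnet $\Upsilon$.** This is a model of the group-cohomology type [9]. Triangulate $\mathbb Z^2$ by the diagonals $(1,1)$ and color the vertices by $x_1+x_2$ mod 3. For $\mathbb Z_2$-valued configurations $s,t$, put
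$$\Sigma(s)=\sum_{\text{triangles}}s_us_vs_w,\qquad \Xi(s,t)=\sum_v s_v(s_v+t_v)\,C_v(s,t).$$
Here $C_v$ is the sum, over the six triangles at $v$, of the product of the two other variables. These are taken from $t$ for colors lower than that of $v$, and from $s$ for higher colors. Each $C_v$ is invariant under the flip of all variables, and telescoping gives $\sum_v(s_v+t_v)C_v=\Sigma(s)+\Sigma(t)$.

Regard the variables as neutral qubits, on which $T$ is the flip followed by complex conjugation. The commuting diagonal automorphisms $U(s)=\mathrm{Ad}(-1)^{\Sigma(s)}$ and $V(s,t)=\mathrm{Ad}(-1)^{\Xi(s,t)}$ are LGAs, and
$$V(s,t)^\tau=V(s,t)\,U(s)\,U(t).\tag{2.4}$$
Give the layer $x_3=z$ two such sets of qubits, $s_z$ and $t_z$. Let $\Pi_0$ have $|00\rangle+|11\rangle$ on each site, and set
$$\Upsilon=\Pi_0\circ\prod_zV_z,\qquad V_z=V(s_z,t_{z+1}).\tag{2.5}$$
This state is symmetric, because $U(s_z)U(t_z)$ preserves $\Pi_0$.

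**Theorem.** *(a) The eight states $\Psi_n=\psi^{\otimes n_1}\otimes\psi_3^{\otimes n_2}\otimes\Upsilon^{\otimes n_3}$, $n\in\{0,1\}^3$, are pairwise inequivalent.*

*(b) Let $n\neq0$ and let $\Pi$ be a symmetric product state. No symmetric invertible state coincides with $\Psi_n\otimes\Pi$ on $x_3\geq0$ and is quasi-equivalent to a symmetric product state on a cone around the negative $x_3$-axis.*

**Remark.** These are phases of electrons. Up to an even shift of charge, every site space (2.1) embeds symmetrically in a Fock space of spin-$\frac12$ electrons. The embedded state is equivalent to the original one, by an on-site exchange with an added site. Band insulators fill at most two equivalence classes, since by the K-theoretic classification [18] weak insulators are stacks of layers that cancel in pairs. Hence at least six of the $\Psi_n$ are inequivalent to every band insulator.

Let $\mathcal S$ be the class of symmetric states $\Psi$ such that $\Psi\circ\beta$ is a symmetric product state for some charge-conserving LGA $\beta$. It contains every $\Psi_n$.

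**Proposition 1.** *There are two multiplicative maps $I_1,I_2:\mathcal S\to\{\pm1\}$, equal to 1 on product states, with the following property. If a symmetric invertible state is quasi-equivalent to $\Psi\in\mathcal S$ on a cone around $e_3$, and to $\Psi'\in\mathcal S$ on a cone around $-e_3$, then $I_j(\Psi)=I_j(\Psi')$ for $j=1,2$. Moreover,*
$$I_1(\psi)=I_1(\psi_3)=-1,\qquad I_2(\psi_3)=-I_2(\psi),\qquad I_1(\Upsilon)=I_2(\Upsilon)=1.\tag{2.6}$$

**Proposition 2.** *Part (b) of the Theorem holds for $\Psi_n=\Upsilon$.*

These imply the Theorem. The pair $(I_1,I_2)(\Psi_n)$ determines $(n_1,n_2)$, so (b) follows.

For (a), suppose that $\Psi'=\Psi\circ\alpha$ with $\alpha$ symmetric. Then $\Psi\circ\alpha_-$ is symmetric and invertible. It equals $\Psi$ on $x_3\ge0$ and is quasi-equivalent to $\Psi'$ on a lower cone (see the Appendix). So equivalent states $\Psi_n,\Psi_{n'}$ have $(n_1,n_2)=(n_1',n_2')$.

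We can then cancel $\psi$ and $\psi_3$ by stacking with the complementary bands. Indeed, a real rotation between two copies of the range of $1-P$ takes $P\oplus(1-P)$ symmetrically to $1\oplus0$. If $n_3\ne n_3'$, it follows that $\Upsilon$ is equivalent to a product state, which contradicts Proposition 2.

## 3. Invertible states as representations over a circle

Far from the origin, an LGA displaces observables by a vanishing angle. We therefore retain only the azimuth of a site.

A *system* over a circle or a closed interval is a countable family of graded matrix algebras, each placed at a point. We write $\mathfrak A_K$ for the algebra of the sites in $K$. End points of arcs and cut points are chosen to carry no site. An automorphism is *supported* in $K$ if it is trivial outside $K$, and it then preserves $\mathfrak A_K$.

Representations act on separable Hilbert spaces with a grading $\Gamma$, and automorphisms are even. For a homogeneous unitary $u$, put $\mathrm{ad}(u)(a)=(-1)^{|u||a|}uau^*$. Let $M_\lambda(K)=\lambda(\mathfrak A_K)''$. We write $\sim$ for quasi-equivalence. Two representations *agree* on $K$ if their restrictions to $\mathfrak A_K$ are quasi-equivalent.

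A representation is *factorial* if its von Neumann algebra is a graded factor, that is, has trivial even center. It is *pure* if it is irreducible. Restrictions of factorial representations are factorial. If $\lambda$ agrees on $K$ with a pure representation $\mu$ of $\mathfrak A_K$, then
$$\lambda\cong\mu\otimes\lambda',\qquad\text{with }\lambda'\text{ pure if }\lambda\text{ is pure}.\tag{3.1}$$
An *ancilla* is a pure representation of additional sites placed at one point.

A factorial $\lambda$ is *cuttable* if the following holds for any finite set of points with disjoint neighborhoods. There are automorphisms $\beta_i$, supported in these neighborhoods, such that $\lambda\circ\prod\beta_i$ is quasi-equivalent to the tensor product of its restrictions to the arcs between the points.

We call $\lambda$ *tame* if $\lambda\otimes\lambda'$ is cuttable for some $\lambda'$. We call it *invertible*, with inverse $\lambda'$, if moreover $\lambda$, $\lambda'$ and the pieces can be taken pure. A tame representation is *split*: on two disjoint closed arcs it is quasi-equivalent to the tensor product of its restrictions.

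An *$\epsilon$-circuit* is a product of layers of automorphisms, called gates, supported in disjoint arcs, such that the maximal lengths in the layers add up to less than $\epsilon$. An automorphism is *admissible* if, for every $\epsilon$, it is an $\epsilon$-circuit up to an inner automorphism. A *band* is a subset of $\mathbb Z^3$ that avoids cones around $\pm e_3$. LGAs supported in a plane $x_3=\mathrm{const}$ or in a band are admissible (see the Appendix).

Admissible automorphisms preserve cuttability. To see this, let $\beta$ cut $\lambda$, and let $\delta'$ be the circuit $\delta$ with the gates across the cuts deleted. Then $\delta^{-1}\beta\delta'$ is supported near the cuts and cuts $\lambda\circ\delta$.

We also need these notions when a finite abelian group $G$ acts on-site. In the *$G$-version* we require that:

- all automorphisms commute with $G$, and all classes of representations are $G$-invariant;
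- pure representations contain a $G$-invariant vector state;
- an element of $G$ that acts as $F$ does so on auxiliary systems too.

The proofs below hold verbatim in this version. For $G=\langle r_{\pi/8}\rangle$, we call an invertible representation *charged*.

Two devices will be used repeatedly.

*Removing a spectator.* Suppose that $(X\otimes Y')\circ\beta\sim\widetilde X\otimes Y'$, where $Y'$ is invertible and $\beta$ is supported in a compact subarc of an open arc $O$. Tensor with an inverse $Y''$ of $Y'$. Cut $Y'\otimes Y''$ at two points of $O$, on either side of the support, and discard the outer piece. This replaces $Y'$ by an ancilla in $O$.

*Matching ancillas.* Two ancillas $E_1,E_2$ on the same sites are related by a permutation of tensor factors, once each is tensored with $(E_1\otimes E_2)^{\otimes\infty}$.

**Lemma 1.** *Let $Y$ be invertible, and let $X$ be a pure representation that agrees with $Y$ near every point outside a finite set $C$ of interior points.*

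*(a) If $C=\emptyset$, then $X\cong Y$. If also $X=Y\circ\beta$, with $\beta$ supported in a compact subarc of an open arc $O$, then $\beta=\mathrm{ad}(u)$ with $u\in M_Y(O)$.*

*(b) If $C=\{c\}$, then $(X\otimes E)\circ\beta\cong Y\otimes E$ for an ancilla $E$ and some $\beta$ supported arbitrarily close to $c$.*

**Proof of Lemma 1.** Cut $Y\otimes Y'$ finely into pure pieces, with each point of $C$ inside its own arc and outside the supports of the cutting automorphisms. Apply the same automorphisms to $X\otimes Y'$. On the arcs that miss $C$ we find the same pure pieces. By (3.1), what remains is a pure representation $X_*$ of the arcs that meet $C$. This gives the first claim of (a).

Let $Y_*$ be the product of the pieces of $Y\otimes Y'$ on the arcs that meet $C$. Add a copy of $Y_*$, exchange it with $X_*$, undo the cuts and remove the spectator $Y'$. We get
$$(X\otimes E)\circ\beta\cong Y\otimes E'\otimes X_*.\tag{3.2}$$
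Here $E,E'$ are products of ancillas at the points of $C$, and $\beta$ is a product of automorphisms supported near those points. If $C=\{c\}$, then $X_*$ is an ancilla, and matching gives (b).

For the second claim of (a), write $\beta=\mathrm{ad}(u)$ with $u$ homogeneous. Cut $Y\otimes Y'$ inside $O$ on both sides of the support. Then $u\otimes1$ graded-commutes with the outer piece. So it belongs to the algebra of the inner piece, which lies in $M_{Y\otimes Y'}(O)$. A slice map gives $u\in M_Y(O)$. ∎

Let $\rho$ be an automorphism of a graded factor with $\rho^2=\mathrm{ad}(u)$. Then
$$\rho(u)=\kappa(\rho)\,u,\qquad\kappa(\rho)^2=(-1)^{|u|}.\tag{3.3}$$
This is Connes' obstruction [19]. It is multiplicative under tensor products. It is unchanged under $\rho\mapsto\mathrm{ad}(v)\rho$, as one checks by replacing $u$ with $v\rho(v)u$.

We turn to canonical purification. For a factorial $\lambda$, put $M=\lambda(\mathfrak A)''$ in standard form [20], with modular conjugation $J$. An even normal state $\phi$ has a canonical vector $\Omega_\phi$. A linear or antilinear automorphism $\alpha$ of $M$ has a canonical implementation $\hat\alpha$, which commutes with $J$ and fixes the canonical vectors of invariant states.

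Put $\Gamma=\hat F$ and $\mathcal J=\mathcal KJ$, where $\mathcal K$ equals $1$ on even vectors and $i$ on odd vectors. Then $\mathcal J^2=1$. Let $a\mapsto\bar a$ be the antilinear map onto the conjugate algebra $\bar{\mathfrak A}$, whose sites keep their positions. The *double* of $\lambda$ is the representation of $\mathfrak A\otimes\bar{\mathfrak A}$ given by
$$D(\lambda)(a)=\lambda(a),\qquad D(\lambda)(\bar a)=\mathcal J\lambda(a)\mathcal J.\tag{3.4}$$
The antilinear flip $j:a\leftrightarrow\bar a$ is implemented in it by $\mathcal J$.

**Lemma 2.** *(a) $D(\lambda)$ is pure, and $D(\lambda)\cong\lambda\otimes\bar\lambda$ if $\lambda$ is pure. There are equivalences, matching canonical vectors,*
$$D(\lambda\otimes\mu)\cong D(\lambda)\otimes D(\mu),\quad D(\lambda\circ\alpha)\cong D(\lambda)\circ(\alpha\otimes\bar\alpha),\quad D(\bar\lambda)\cong D(\lambda)\circ(F\otimes1).$$

*(b) If $\lambda$ is tame, then $D(\lambda)$ is invertible, and the restriction $\lambda|_K$ to a closed arc is tame. Moreover, $D(\lambda|_K)$ agrees with $D(\lambda)$ on every subarc at positive distance from the complement of $K$.*

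*(c) If an antilinear automorphism $\tau$ extends to $M$, then the unitary $R=\mathcal J\hat\tau$ implements $a\mapsto\overline{\tau a}$, $\bar a\mapsto F\tau a$. It fixes $\Omega_\phi$ for $\tau$-invariant $\phi$.*

*(d) Suppose that an automorphism $\rho$ extends to $M$ and that $\rho^2=\mathrm{ad}(u)$ with $u\in M$. Then $j$ is implemented in $D(\lambda)\circ(\rho\otimes1)$ by $\mathcal J_\rho=u\Gamma^{|u|}\mathcal J\hat\rho^{-1}$. If $u$ is even, then $\mathcal J_\rho^2=\kappa(\rho)$.*

**Proof of Lemma 2.** Part (a) is checked in the Appendix.

For (b), if $\beta$ cuts $\lambda\otimes\lambda'$, then $\beta\otimes\bar\beta$ cuts $D(\lambda)\otimes D(\lambda')$ into pure pieces. An extra cut outside $K$ shows that $\lambda|_K$ is tame. For the last claim, cut inside $K$ between the subarc and the complement of $K$. On the subarc, both doubles then come from the double of the same inner piece.

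Part (c) follows from $\hat\tau\mathcal J=\Gamma\mathcal J\hat\tau$.

In (d), conjugation by $u\Gamma^{|u|}$ is $\rho^2$ on $M$ and is trivial on $\mathcal JM\mathcal J$. Hence $\mathcal J_\rho$ exchanges $\rho(a)$ with $\mathcal Ja\mathcal J$. For even $u$ one has $\hat\rho^2=u\mathcal Ju\mathcal J$, and so $\mathcal J_\rho^2=u\mathcal J\rho^{-1}(u)\mathcal J\hat\rho^{-2}=\kappa(\rho)$. ∎

## 4. Symmetry defects and their spin

Let $Y$ be invertible over the oriented circle, and let $a$ be an on-site automorphism with $Y\circ a\cong Y$. A *soliton* for $a$ is an automorphism $\rho$ of the algebra of an open arc $O$ with two properties:

- it is the identity to the left of a compact subarc, called its support, and it equals $a$ to the right;
- $Y\circ\rho\sim Y$ on $O$, so that $\rho$ extends to $M_Y(O)$.

Ancillas may be added to $Y$ inside the support, and we omit them from the notation. In the $G$-version, with $a\in G$, the soliton is called *equivariant*. It is extended to ancillas that lie to its left by the identity, and to those on its right by $a$.

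Solitons can be moved. Given a point $d$ outside the support, continue $\rho$ by $a$ up to $d$ and by the identity beyond. The resulting representation agrees with $Y$ away from $d$. By Lemma 1(b), a correction near $d$ makes this automorphism unitarily implemented. It follows that $\rho$ is normal on any arc that contains its support and is not dense. Also, $a$ times the inverse of the corrected automorphism is a soliton near $d$. Thus there are solitons with arbitrarily small support everywhere.

By Lemma 1(a), two solitons for $a$ differ by $\mathrm{ad}(v)$, with $v$ localized in any open arc containing both supports. If both are equivariant, then $v$ is an eigenvector of $G$.

If $a^2=1$, then $\rho^2=\mathrm{ad}(u)$ with $u$ localized near the support. So $\kappa(Y,a):=\kappa(\rho)$ does not depend on the soliton.

Now let $\rho$ be equivariant. Choose an equivariant *partner* $\rho'$ for the same $a$, supported to the left of $\rho$, and write $\rho=\mathrm{ad}(W)\rho'$. The two solitons commute, so
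$$\rho(W)=\theta(\rho)\,W\tag{4.1}$$
for a phase $\theta(\rho)$, the *spin* of $\rho$. A change of partner multiplies $W$ on the right by an element fixed by $\rho$, so the partner does not matter. The spin is multiplicative under tensor products, and
$$\theta(\rho^m)=\theta(\rho)^{m^2},\qquad \theta(\mathrm{ad}(v)\rho)=(-1)^{|v|}z\,\theta(\rho)\ \text{ if }a(v)=zv,\qquad\kappa(\rho)=\theta(\rho)^2\ \text{ if }a^2=1.\tag{4.2}$$
The first formula follows from $\rho^m=\mathrm{ad}(W^m)\rho'^m$. For the second, replace $W$ by $vW$ and use $\rho(v)=z\,\mathrm{ad}(W)(v)$, with the partner taken to the left of $v$. For the third, note that $u=W^2u'$ and $\rho(u')=u'$.

Conjugating a soliton by a fine circuit gives a soliton. Hence $\kappa$ and $\theta$ are invariant under admissible automorphisms whose gates respect the relevant symmetries.

**Lemma 3.** *A charged $Y$ has an equivariant soliton for $r_{\pi/4}$.*

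**Proof of Lemma 3.** Let $b$ be $r_{\pi/8}$ restricted to an arc $[c,d]$, and put $X=Y\circ b$. Write $\approx$ for equivalence up to ancillas and automorphisms near $c$ and near $d$. By (3.2), $X\approx Y\otimes X_*$.

Since $b$ is on-site, $X_*$ is split: $X_*\sim X_c\otimes X_d$. The tensor product of the even parts of the two graded factors is the fixed-point algebra of a finite group acting on a type I factor. It therefore has minimal projections. So each graded factor is either $B(\mathcal H)$, or $B(\mathcal H)$ tensored with the Clifford algebra on one generator. In both cases its tensor square is a type I factor. By (3.1), $X_*\otimes X_*$ is thus a product of two ancillas, and
$$Y\circ b^2\approx X\otimes X_*\approx Y\otimes X_*\otimes X_*\approx Y.$$
Match the ancillas and restrict to an arc around $c$. ∎

For such a soliton $\rho$, put
$$\iota_Q(Y)=\theta(\rho)^8,\qquad\theta_F(Y)=\theta(\rho^4)=\iota_Q(Y)^2.\tag{4.3}$$
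By (4.2), these phases do not depend on $\rho$, and $\theta_F$ is the spin of every soliton for $F$. Also $\theta_F^4=\kappa(Y,F)^2=\pm1$. Time reversal turns $\rho$ into a soliton for $r_{-\pi/4}$ and conjugates its spin. So $\iota_Q(Y^\tau)=\iota_Q(Y)^{-1}$.

**Lemma 4.** *The Fock representation $Y_P$ of a 2d band projector $P$ is charged, and $\theta_F(Y_P)^4=(-1)^{\mathrm{Ch}(P)}$.*

**Proof of Lemma 4.** The complementary band gives an inverse. Let $\Lambda_j$ be the indicator of $x_j\ge0$. The operator $P\Lambda_2P+P^\perp\Lambda_2P^\perp$ commutes with $P$, and its difference from $\Lambda_2$ decays rapidly away from the $x_1$-axis. Up to trace class it therefore equals $\Lambda_2+k_++k_-$, with $k_\pm$ supported in narrow sectors around the two half-axes.

The exponentials of $i(\Lambda_2+k_++k_-)$ are thus implemented in $Y_P$. Consequently $v=e^{i\pi(\Lambda_2+k_+)}$ defines a soliton for $F$ near the positive half-axis. The implementer $u$ of $v^2$ changes the charge by the index of $Pv^2P$ [21]. Modulo compact operators,
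$$Pv^2P+P^\perp=\Lambda_1e^{2\pi iP\Lambda_2P}\Lambda_1+1-\Lambda_1 .$$
The right side has index $\pm\mathrm{Ch}(P)$ [22, 23]. Now use $\theta_F^4=(-1)^{|u|}$. ∎

## 5. A second square root of the parity spin

Let $S$ be the exchange of the two copies in $Y\otimes Y$.

**Proposition 3.** *Every invertible $Y$ over the circle has a phase $\iota(Y)$, defined without reference to a charge. It is multiplicative, trivial on product representations and invariant under admissible automorphisms, and $\iota(\bar Y)=\iota(Y)^{-1}$. If $Y$ is charged, then $S$ has solitons, and*
$$\kappa(Y\otimes Y,S)=\theta_F(Y)^2,\qquad \iota(Y)^2=\theta_F(Y).\tag{5.1}$$

**Proof.** *Construction.* Let $f$ be the parity of the second copy and put $g=Sf$. Then $g^2=F$ and $fgf=g^{-1}$.

Choose arcs $K=[p,q]\subset K^+=[p^-,q]$ with $p^-<p$, and put $N=(Y\otimes Y)|_K$. The double $D(N)$ acts on four sheets $1,2,\bar1,\bar2$ over $K$. We define a second representation of the same sheets by doubling twice:
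$$Z=D(Y|_{K^+})\big|_K\ \text{ on the sheets }(1,\bar2),\qquad X=D(Z).\tag{5.2}$$
The flip $j$ is the same for $X$ and for $D(N)$.

By Lemma 2(b), $Z$ agrees with $Y\otimes\bar Y$ away from $q$, and with the pure representation $D(Y|_{K^+})$ away from $p$. Lemma 2 then gives
$$X\sim\begin{cases}D(N)\circ(f\otimes1)&\text{near }p,\\ D(N)\sim Y\otimes Y\otimes\bar Y\otimes\bar Y&\text{on interior arcs},\\ D(N)\circ(S\otimes1)&\text{near }q.\end{cases}\tag{5.3}$$
The factor $f$ in the first line comes from $D(\bar\lambda)\cong D(\lambda)\circ(F\otimes1)$, applied to the pair $(\bar2,2)$. In the last line, sheet $1$ is glued to $\bar2$ and sheet $2$ to $\bar1$. Hence $X'=X\circ(f\otimes1)$ agrees with $D(N)$ near $p$, and with $D(N)\circ(g\otimes1)$ near $q$.

The flip $j_Z:1\leftrightarrow\bar2$ of the first doubling extends to the von Neumann algebra of $Z$. Apply Lemma 2(c) to it. The resulting unitary $R$ acts in $X$ by
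$$1\mapsto2,\qquad2\mapsto F1,\qquad\bar2\mapsto\bar1,\qquad\bar1\mapsto F\bar2 .$$
In $X'$ it therefore implements $g^{-1}\otimes\bar g^{-1}$. It fixes $\Omega_\phi$ for every even normal $j_Z$-invariant state $\phi$. In particular, $X'$ contains a vector state invariant under $g\otimes\bar g$.

Compose $X'$ with $g^{-1}\otimes1$ restricted to the right of an interior point $c$. The result agrees with $D(N)$ away from $c$. Apply Lemma 1(b) with $G=\langle g\rangle$, remove the spectator $\bar Y\otimes\bar Y$, and invert the automorphism. This produces an equivariant soliton $\rho$ for $g$ on $Y\otimes Y$.

For any such soliton supported inside $K$, with ancilla $E$, Lemma 1(a) and (5.3) give
$$X'\otimes D(E)\cong D(N\otimes E)\circ(\rho\otimes1).\tag{5.4}$$
Let $\Omega_E$ be the canonical vector of an invariant vector state of $E$. Let $\eta$ be the image of $\Omega_\phi\otimes\Omega_E$ under (5.4). On the right side, $g\otimes\bar g$ is implemented by $\hat g$. By irreducibility,
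$$\hat g\,\eta=\ell\,\eta,\tag{5.5}$$
with $\ell$ independent of $\phi$ and $\ell^4=1$. We define
$$\iota(Y)=\theta(\rho)\,\ell.\tag{5.6}$$

Replace $\rho$ by $\mathrm{ad}(v)\rho$, where $g(v)=zv$. Then $\eta$ becomes $v\Gamma^{|v|}\eta$, so $\ell$ is multiplied by $z$. Since $z^2=(-1)^{|v|}$, (4.2) shows that $\theta(\rho)$ is multiplied by $z^3=z^{-1}$. Thus $\iota$ does not depend on $\rho$. Taking tensor products of all the data shows that it is multiplicative.

*Invariance.* We first claim that $\iota(Y)=1$ if $Y\circ\beta$ has a pure factor on an arc $[c_1,c_2]$ inside $K$, for some $\beta$ supported near $c_1$ and $c_2$.

The construction is covariant under $\beta$ applied to each sheet, so we may compute with $Y\circ\beta$. By (3.1) and the split property, its restriction to $K^+$ factorizes at $c_1$ and at $c_2$. Write $\lambda_L\otimes\lambda_R$ for the factorization on $K$ at $c_2$. Then $Z\sim(\lambda_L\otimes\bar\lambda_L)\otimes D(\lambda_R)$.

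Let $\rho$ and $\rho'$ be $g$ restricted to the right of $c_2$ and of $c_1$, respectively. Then $W$ belongs to the pure factor, so $\theta(\rho)=1$.

Choose even normal states $\phi_L,\phi_R$. Let $\phi$ be the product of $\phi_L\otimes\bar\phi_L$ with the vector state of $\Omega_{\phi_R}$. The identities of Lemma 2(a) that led to (5.3) now hold for these states. They show that $\eta$ is, up to a phase, the canonical vector of $(\phi_L\otimes\phi_R)^{\otimes2}$. That state is $g$-invariant, so $\ell=1$. This proves the claim.

The claim has four consequences.

- If $Y_1$ and $Y_2$ agree near an interior point of $K$, then $\iota(Y_1)=\iota(Y_2)$. Indeed, both satisfy the hypothesis of the claim after tensoring with an inverse of $Y_2$.
- The same argument gives invariance under admissible automorphisms.
- $\iota$ does not depend on $K$ or $K^+$. Two overlapping choices are related by a homeomorphism of the circle that is the identity near a common interior point, and the first consequence applies.
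- For a closed arc $I$, the invertible representation $D(Y|_I)$ agrees with $Y\otimes\bar Y$ inside $I$ and has no sites outside $I$. Hence $\iota(Y)\iota(\bar Y)=1$.

*The identities (5.1).* Let $Y$ be charged, and put $h=r_{\pi/2}\otimes r_{\pi/2}$. Choose $\phi$ invariant under $r_{\pi/2}\otimes\bar r_{\pi/2}$ as well. The construction above can then be run with $G=\langle g,h\rangle$, so $\rho$ commutes with $h$.

We may assume that $f$ acts on the ancillas, commutes there with $h$, and satisfies $fgf=g^{-1}$. For this, replace $E$ by $E\otimes E$, with $g$ acting as $g\otimes g^{-1}$ and $f$ as the exchange.

The automorphism $\varrho=\rho f$ equals $f$ to the left of the support and $S$ to the right. So $\varrho^2=\mathrm{ad}(u)$, with $u$ localized near the support. By (5.4),
$$D(Z\otimes E)\cong D(N\otimes E)\circ(\varrho\otimes1).\tag{5.7}$$
On the left, $j$ is implemented by an even antiunitary involution. On the right, it is implemented by $\mathcal J_\varrho$. The two agree up to a phase, so Lemma 2(d) shows that $u$ is even and $\kappa(\varrho)=1$.

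Let $\sigma$ be a parity soliton on the second copy. Then $\rho\sigma$ is a soliton for $S$, so we may choose a soliton $s$ for $S$ supported to the right of $\sigma$. The automorphisms $s$ and $\sigma^{-1}f$ act on disjoint arcs, and their product differs from $\varrho$ by an inner automorphism. By (3.3), $\kappa(\sigma^{-1}f)=\kappa(\sigma)^3=\kappa(\sigma)^{-1}$. Hence
$$\kappa(s)=\kappa(\sigma)=\theta_F^2,$$
which is the first identity.

Next, write $h(u)=zu$. We compute $z$ in two ways.

First, the vector $\eta$ represents a state invariant under $j$ and under $h\otimes\bar h$ in (5.7). So $\mathcal J_\varrho\eta$ is proportional to $\eta$, and $\hat h\eta=\ell'\eta$ for a phase $\ell'$. Since $\hat h^2=\Gamma=\hat g^2$, we have $\ell'^2=\ell^2$. The formula for $\mathcal J_\varrho$ gives $\hat h\mathcal J_\varrho=z\mathcal J_\varrho\hat h$. Applying this to $\eta$, we find
$$z=\ell'^2=\ell^2.\tag{5.8}$$

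Second, let $\rho_Q$ be an equivariant soliton for $r_{\pi/4}$ on $Y$. Then $\zeta=\rho_Q^2\otimes\rho_Q^2$ is a soliton for $h$ that commutes with $g$, $h$ and $f$, and $\theta(\zeta)=\iota_Q$. Place it between $\rho$ and its partner $\rho'$. It commutes with both, so $\zeta(W)=mW$ for a phase $m$.

Put $\varrho'=\rho'f$ and write $\varrho'^2=\mathrm{ad}(u')$. Up to a phase, $u=W\varrho'(W)u'$. The soliton $\zeta$ acts as $h$ on $u$, fixes $u'$, and commutes with $\varrho'$. Therefore
$$z=m^2.\tag{5.9}$$

Finally, $\rho\zeta^{-1}$ is an equivariant soliton for $gh^{-1}$. Write $\zeta=\mathrm{ad}(W_\zeta)\zeta'$ for a partner $\zeta'$. Applying $\rho\zeta^{-1}$ to $WW_\zeta^*$ gives
$$\theta(\rho\zeta^{-1})=\theta(\rho)\,\iota_Q\,m^{-1}.$$
The involution $gh^{-1}$ is conjugate to $S$ by $1\otimes r_{\pi/2}$. By (4.2) and the first identity, the square of this spin is $\theta_F^2$. With $\iota_Q^2=\theta_F$, this yields $\theta(\rho)^2=\theta_F\,m^2$. Now (5.8) and (5.9) give
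$$\iota^2=\theta(\rho)^2\ell^2=\theta_F\,\ell^4=\theta_F .\qquad∎$$

For charged $Y$, we thus have two signs
$$\chi_1(Y)=\theta_F(Y)^4,\qquad\chi_2(Y)=\iota(Y)/\iota_Q(Y).\tag{5.10}$$
They are multiplicative and trivial on product representations. They are invariant under charge-conserving admissible automorphisms and under $Y\mapsto Y^\tau$. In physical terms they stand for $(-1)^{\sigma_H}$ and $(-1)^{(c-\sigma_H)/8}$, but we do not use this interpretation.

Let $Y_3$ be $Y$ with all charges tripled. This does not change $\iota$ or $\theta_F$. It replaces $\rho_Q$ by $\rho_Q^3$, and hence $\iota_Q$ by $\iota_Q^9=\iota_Q\theta_F^4$. So
$$\chi_1(Y_3)=\chi_1(Y),\qquad\chi_2(Y_3)=\chi_1(Y)\,\chi_2(Y).\tag{5.11}$$

## 6. Proof of Proposition 1

We identify pure states with their GNS representations.

**Lemma 5.** *Let an invertible 3d representation factorize as $x\otimes y$, where $x$ is pure and carried by a band $B$. Then $x$ is charged over the circle.*

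**Proof of Lemma 5.** We use the exchange trick of [24]. Write $x\otimes y\otimes y'\cong\Pi\circ\gamma$. Add a copy of $\mathfrak A_B$ in a product state $\Pi_B$, and let $S_B$ exchange the two copies. Then
$$(\Pi\otimes\Pi_B)\circ\gamma S_B\gamma^{-1}\cong\xi\otimes x,\qquad\xi=(\Pi_B\otimes y\otimes y')\circ\gamma^{-1}.$$
Write $S_B$ as the product of its restrictions $S_j$ to thin azimuthal sectors. By (A.1), $\gamma S_j\gamma^{-1}$ equals $\gamma^{\Lambda_j}S_j(\gamma^{\Lambda_j})^{-1}$ up to an inner automorphism, where $\Lambda_j$ is a slightly larger conical region. So $\gamma S_B\gamma^{-1}$ is admissible, and $\xi\otimes x$ is cuttable into pure pieces. ∎

A *wall* is an invertible 3d representation $Y$ that is quasi-equivalent to product states on cones around $\pm e_3$. By (3.1), it is the product of these with a factor $x$ carried by a band. For $\chi=\chi_1$ or $\chi_2$, put $\chi(Y)=\chi(x)$. This does not depend on the cones, and $\chi(Y^\tau)=\chi(Y)$.

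Suppose that a wall $Y$ agrees with $\Pi$ on the union $C$ of the two cones. Let $\gamma$ be a charge-conserving LGA such that $\Pi\circ\gamma$ is a wall. Then $Y\circ\gamma$ is a wall, and
$$\chi(Y\circ\gamma)=\chi(Y)\,\chi(\Pi\circ\gamma).\tag{6.1}$$
Indeed, by (A.1), $\gamma=\gamma^C\gamma'$ up to an inner automorphism, with $\gamma'$ supported in a band. So $Y\circ\gamma\cong(x\otimes\Pi|_C\circ\gamma^C)\circ\gamma'$. The same formula holds for $\Pi\circ\gamma$, with a product state in place of $x$. Since $\gamma'$ is admissible, (6.1) follows.

Let $\Psi\in\mathcal S$ with $\Psi\circ\beta=\Pi$. The LGA $\gamma=\beta^{-1}\beta^\tau$ preserves $\Pi$. Hence its truncations $\gamma_\pm=\beta_\pm^{-1}\beta_\pm^\tau$ produce walls. Put
$$I^\pm(\Psi,\beta)=\chi(\Pi\circ\gamma_\pm).\tag{6.2}$$

Let $\varphi$ be symmetric and invertible. Suppose that it is quasi-equivalent to $\Psi$ on an upper cone and to $\Psi'$ on a lower cone, where $\Psi'\circ\beta'=\Pi'$. Then $Y=\varphi\circ\beta_+\beta'_-$ is a wall, and $Y^\tau=Y\circ\gamma_+\gamma'_-$. By (6.1),
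$$I^+(\Psi,\beta)\,I^-(\Psi',\beta')=1.$$
Take first $\varphi=\Psi=\Psi'$. This shows that $I^+=I^-$, and that neither depends on $\beta$. We call the common value $I_1(\Psi)$ for $\chi=\chi_1$ and $I_2(\Psi)$ for $\chi=\chi_2$. The general case is the interface property. Multiplicativity is clear.

It remains to prove (2.6). For $\Upsilon$, take $\beta=\prod V_z$. By (2.4), the wall is $\Pi_0\circ U(s_0)$, and both signs equal 1.

For $\psi$, parallel transport along the path of projectors gives unitaries $u(k)$ with $P=uP_0u^*$. The Bogoliubov automorphism $\beta$ of $u$ is a charge-conserving LGA. The automorphism $\gamma$ comes from
$$v(k)=u(k)^*\,\Theta^{-1}u(-k)\,\Theta,$$
which commutes with $P_0$. Let $e_i(k)$ be the image under $u(k)$ of a constant frame of $P_0$. The valence block of $v(k)$ is then the sewing matrix $w(-k)$ times a constant matrix.

For each $(k_1,k_2)$, the truncation $\gamma_+$ comes from a unitary $v_+$ on the half-line $x_3\geq0$, a lift of $v$ to the Toeplitz algebra. The wall is the Fock state of $v_+^*P_0v_+$. By the definition of the K-theoretic index map, $[v_+^*P_0v_+]-[P_0]$ is, up to sign, the index bundle of the Toeplitz family of that valence block. Its Chern number is $\pm\nu(w)$ [25, Ch. 5].

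The difference $v_+^*P_0v_+-P_0$ decays rapidly in $x_3$. Cut it off outside a thick slab and take the nearby spectral projector. This changes the state by an LGA whose terms outside a band are summable, and so does not change $\chi$. The wall becomes a 2d band insulator of Chern number $\pm\nu(w)$. Lemma 4 and (2.3) give
$$I_1(\psi)=(-1)^{\nu(w)}=(-1)^{KM^s}=-1.$$
The wall of $\psi_3$ is the same representation with tripled charges, so (5.11) completes (2.6). ∎

## 7. Proof of Proposition 2

Suppose that a state $\varphi$ as in part (b) exists for $\Upsilon$. Then $\varphi\circ\prod_{z\geq0}V_z$ is a product state on $x_3\geq1$, and it is quasi-equivalent to one on a lower cone. Let $x$ be its remaining factor. It is carried by a band that contains the qubits $s=s_0$, and it is charged by Lemma 5.

Restrict the representation of $\varphi$ to this band together with the qubits $t=t_1$. With $V=V(s,t)$, the restriction is quasi-equivalent to
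$$\omega=(x\otimes\mathrm{tr}_t)\circ V,\tag{7.1}$$
where $\mathrm{tr}_t$ is the tracial representation. So $\omega$ is tame, and $\omega^\tau\sim\omega$.

By (2.4), the last relation implies $x^\tau\cong x\circ U(s)$. Hence $\theta_F(x)=\theta_F(x)^{-1}$, and (5.1) gives
$$\kappa(x\otimes x,S)=1.\tag{7.2}$$

Identify the conjugate algebra with a second copy of the original one by $a^{(2)}=\overline{\tau a}$. Since $F\tau=\tau^{-1}$, the automorphism of Lemma 2(c) becomes the exchange $S$. It is therefore a symmetry of $D(\omega)$, and of $D(\omega|_I)$ for any closed arc $I$. We compute $\kappa(D(\omega),S)$ in two ways.

First, compose $D(\omega|_I)$ with $S$ restricted to the right of an interior point. The result agrees with $D(\omega|_I)$ away from that point. Lemma 1(b), on the interval $I$, gives a soliton $\rho$ that is implemented by a homogeneous unitary $W$. Then $u=W^2$ is even and is fixed by $\rho=\mathrm{Ad}\,W$. By Lemma 1(a), $u$ is localized near the support. There $D(\omega|_I)$ agrees with $D(\omega)$, by Lemma 2(b). Thus
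$$\kappa(D(\omega),S)=1.\tag{7.3}$$

Second, on the second copy, $\bar x$ becomes $x^\tau$ and $\bar V$ becomes $V^\tau=VU(s)U(t)$. The double of $\mathrm{tr}_t$ is the product of the vectors $|01\rangle+|10\rangle$. Hence
$$D(\omega)\cong(x\otimes x\otimes L)\circ(V\otimes V),\qquad L=D(\mathrm{tr}_t)\circ U(t^{(2)}).\tag{7.4}$$
The gates of $V\otimes V$ commute with $S$, so this factor does not affect $\kappa$.

Add qubits $y$ in the product state $|+\rangle$, and let the symmetry act on them by the flip $\mathsf X$. This does not change $\kappa$. On each site, exchange $y$ with the subspace spanned by $|01\rangle$ and $|10\rangle$, acting trivially on the complement. This unitary commutes with the symmetry. It turns $L\otimes|+\rangle$ into an invariant product state tensored with the state $|+\rangle\circ U(y)$ of Levin-Gu type [26].

Let $\mathsf X_H$ be the flip on the half-plane $x_2\geq0$. The latter state is preserved by $U\mathsf X_HU=\mathsf X_H\circ\mathrm{Ad}(-1)^{\sum_in_i}$, where
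$$n_i=y_iy_{i+1}+y_i+y'_i(1+y_i+y_{i+1})+y'_iy'_{i+1}.$$
Here $y_i$ and $y_i'$ are the variables in the rows $x_2=0$ and $x_2=-1$. Keeping only the terms with $i\geq i_0$, for a large $i_0$, gives a soliton $\rho$ near the positive $x_1$-axis.

The flip $\mathsf X_H$ changes $n_i$ by $y_i+y_{i+1}$, and these changes telescope. So $\rho^2=\mathrm{Ad}\,u$ with $u=(-1)^{y_{i_0}}$, and $\rho(u)=-u$. Together with (7.2) and (7.4), this gives $\kappa(D(\omega),S)=-1$, which contradicts (7.3). ∎

## 6′. Conclusions

We have shown that 3d TRI insulators of interacting electrons form at least eight phases, so the strong Fu-Kane-Mele invariant does not classify them. The winding number of the sewing matrix keeps a role: it is the Chern number of the wall between a state and its time reverse. The interacting wall has a second sign, which distinguishes the band insulator of electrons from that of three-electron bound states. This sign exists because the spin of the parity flux has the two square roots $\iota$ and $\iota_Q$. As a 2d by-product, no invertible state with $\chi_2=-1$ is equivalent to two copies of another charged invertible state.

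We have not proved that there are only eight phases. We expect that to require a classification of 2d invertible states. The signs $I_1,I_2$ are defined on the whole class $\mathcal S$, whereas the paramagnet was separated by an obstruction argument. Surfaces with anyons are not invertible, so they are not excluded by part (b) of the Theorem.

## Appendix

**Factorization of LGAs.** The following is a variant of the factorization in [27]. Let $\Lambda=\Lambda_1\cup\Lambda_2$. Suppose that $A=\Lambda\setminus\Lambda_2$ and $A'=\Lambda\setminus\Lambda_1$ are separated by a positive angle outside a bounded set. Then
$$\alpha^\Lambda=\mathrm{Ad}\,v\circ\alpha^{\Lambda_1}(\alpha^{\Lambda_1\cap\Lambda_2})^{-1}\alpha^{\Lambda_2}\tag{A.1}$$
for an even unitary $v\in\mathfrak A$.

To prove this, note that $\alpha_t^\Lambda(\alpha_t^{\Lambda_2})^{-1}$ is generated by the terms $\alpha_t^{\Lambda_2}(\Phi_t(X))$ with $X\subset\Lambda$ meeting $A$. Likewise, $\alpha_t^{\Lambda_1}(\alpha_t^{\Lambda_1\cap\Lambda_2})^{-1}$ is generated by the terms $\alpha_t^{\Lambda_1\cap\Lambda_2}(\Phi_t(X))$ with $X\subset\Lambda_1$ meeting $A$.

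The terms that meet both $A$ and $A'$ are norm-summable by (2.2). For the others, the Lieb-Robinson bound [17] shows that the difference of the two evolved terms is at most $\|\Phi_t(X)\|$ times a polynomial in $\operatorname{diam}X$ times a rapidly decreasing function of $\operatorname{dist}(X,A')$. This is summable over the sets $X$ that meet $A$. The two generators thus differ by an element of $\mathfrak A$, which gives (A.1). All factors commute with any on-site unitary symmetry of the terms.

There are two consequences.

- The class of $\varphi\circ\alpha$ on a cone depends only on the class of $\varphi$, and on the terms of $\alpha$, in a slightly larger cone.
- An LGA supported in a plane or a band is admissible. Take for $\Lambda_1$ and $\Lambda_2$ the unions of alternate thin, slightly overlapping sectors. Each of the three factors in (A.1) then splits into gates, by (A.1) with empty intersection.

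**Proof of Lemma 2(a).** For odd $b\in M'$, one has $\mathcal Kb\mathcal K^*=ib\Gamma$, which anticommutes with the odd elements of $M$. So (3.4) defines a representation.

An even operator in its commutant is central in $M$, hence scalar. An odd one lies in $M'$ and anticommutes with all odd elements of $M'$, including its own adjoint, hence vanishes. Thus $D(\lambda)$ is pure. For pure $\lambda$, (3.1) gives $D(\lambda)\cong\lambda\otimes\bar\lambda$.

For a faithful $\phi$ with modular group $\sigma_t$, the canonical vector defines the state
$$a\bar b\ \mapsto\ i^{|b|}\phi\big(a\,\sigma_{-i/2}(b^*)\big),\qquad|b|\in\{0,1\},$$
on analytic elements. This formula is multiplicative under graded tensor products: when both factors of $b$ are odd, the reordering sign $-1$ cancels $i^2$. Non-faithful states follow by continuity of $\phi\mapsto\Omega_\phi$. Covariance under $\alpha$ is the uniqueness of the standard form.

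Finally, realize $\bar\lambda$ on the same space by $\bar a\mapsto J\lambda(a)J$. In $D(\bar\lambda)$, the element $a$ is then represented by $\mathcal K\lambda(a)\mathcal K^*$. Conjugation by $\mathcal K$ fixes even vectors and, since $\mathcal K^2=\Gamma$, turns $D(\bar\lambda)$ into $D(\lambda)\circ(F\otimes1)$. ∎

## References

1. L. Fu, C. L. Kane, E. J. Mele, Phys. Rev. Lett. 98 (2007) 106803.
2. X.-L. Qi, T. L. Hughes, S.-C. Zhang, Phys. Rev. B 78 (2008) 195424.
3. D. S. Freed, G. W. Moore, Ann. Henri Poincaré 14 (2013) 1927.
4. K. Gawędzki, *2d Fu-Kane-Mele invariant as Wess-Zumino action of the sewing matrix*, arXiv:1606.05581.
5. C. Wang, A. C. Potter, T. Senthil, Science 343 (2014) 629.
6. D. S. Freed, M. J. Hopkins, Geom. Topol. 25 (2021) 1165.
7. S. Bachmann, A. Bols, M. Rahnama, *Many-body Fu-Kane-Mele index*, arXiv:2406.19463.
8. Y. Ogata, arXiv:2101.00426.
9. X. Chen, Z.-C. Gu, Z.-X. Liu, X.-G. Wen, Phys. Rev. B 87 (2013) 155114.
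10. A. Vishwanath, T. Senthil, Phys. Rev. X 3 (2013) 011016.
11. N. Seiberg, E. Witten, Prog. Theor. Exp. Phys. (2016) 12C101.
12. N. Sopenko, *An index for invertible phases of two-dimensional quantum spin systems*, arXiv:2410.02059.
13. N. Sopenko, *Reflection positivity and a refined index for 2d invertible phases*, arXiv:2509.01711.
14. A. Kapustin, N. Sopenko, J. Math. Phys. 61 (2020) 101901.
15. H. Song, S.-J. Huang, L. Fu, M. Hermele, Phys. Rev. X 7 (2017) 011020.
16. S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims, Commun. Math. Phys. 309 (2012) 835.
17. B. Nachtergaele, R. Sims, A. Young, Contemp. Math. 717 (2018) 93.
18. A. Kitaev, AIP Conf. Proc. 1134 (2009) 22.
19. A. Connes, Acta Sci. Math. (Szeged) 39 (1977) 39.
20. U. Haagerup, Math. Scand. 37 (1975) 271.
21. A. L. Carey, C. A. Hurst, D. M. O'Brien, J. Funct. Anal. 48 (1982) 360.
22. A. Kitaev, Ann. Phys. 321 (2006) 2, Appendix C.
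23. E. Fonseca, J. Shapiro, A. Sheta, A. Wang, K. Yamakawa, arXiv:1908.00910, Sec. 3.
24. P. Arrighi, V. Nesme, R. Werner, J. Comput. Syst. Sci. 77 (2011) 372.
25. E. Prodan, H. Schulz-Baldes, *Bulk and Boundary Invariants for Complex Topological Insulators*, Springer, 2016.
26. M. Levin, Z.-C. Gu, Phys. Rev. B 86 (2012) 115109.
27. P. Naaijkens, Y. Ogata, Commun. Math. Phys. 392 (2022) 921.
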